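\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,scale={0.74,0.76},marginratio={1:1}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The critical Stochastic Heat Flow beyond Cole--Hopf]{Universality of the critical 2d Stochastic Heat Flow\\ beyond the Cole--Hopf transform}
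\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the growth equation $\partial_t h=\frac12\Delta h+H(\nabla h)+\beta\xi$ in two space dimensions, up to the times $N\approx e^{4\pi/\beta^2}$ at which a weak noise becomes relevant. For $H(p)=\frac12|p|^2$ this is the KPZ equation, and $e^h$ converges to the critical 2d Stochastic Heat Flow. For general $H$, no linearization, moment formula or explicit invariant measure is available. We prove that if $H$ is even and its Hessian is within a suitable negative power of $\log N$ of the identity, then $h$ follows the KPZ solution driven by the same noise, up to a constant velocity, throughout the subcritical regime and the critical window. As an application, for every fixed smooth even nonlinearity with a nonzero isotropic Hessian at the origin, such as $\sqrt{1+|p|^2}$, the exponential of the height converges to the Stochastic Heat Flow when the correlation length of the noise is at least $(\log N)^4$.
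\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Motivation}
We consider a random interface $h_t(x)$ over a two-dimensional substrate, evolving according to
\begin{equation}\label{eq:main}
\dd h_t=\Big(\tfrac12\Delta h_t+H(\nabla h_t)\Big)\dd t+\dd U_t\,,
\qquad U_t(x):=\beta W_t(x)-\tfrac12\beta^2\|j\|_2^2\,t\,.
\end{equation}
Here $W_t(x):=\int_0^t\!\int j(x-z)\,\xi(\dd s,\dd z)$, where $\xi$ is a space-time white noise and $j$ is a fixed smooth, radial, compactly supported probability density. The deterministic part of $U$ is a convenient normalization.

For $H(p)=\frac12|p|^2$, equation \eqref{eq:main} is the \emph{KPZ equation} \cite{KPZ}. Its Cole--Hopf transform $Y=e^h$ solves the linear equation
\begin{equation}\label{eq:SHE}
\dd Y_t=\tfrac12\Delta Y_t\,\dd t+\beta\,Y_t\,\dd W_t\,,
\end{equation}
so that $Y$ is the partition function of a directed polymer. Two independent paths of length $N$ have expected overlap $\frac1{4\pi}\log N+O(1)$, which makes the noise \emph{marginally relevant}. A transition occurs at $\beta^2\sim 4\pi/\log N$ \cite{CSZ17}, within a window of relative width $1/\log N$ \cite{BC}. For lattice polymers, Caravenna, Sun and Zygouras computed the second moment in this window through renewal theorems for the Dickman subordinator \cite{CSZ19}. They later constructed the scaling limit, the \emph{critical 2d Stochastic Heat Flow} (SHF) $\mathscr Z^\theta_{s,t}(\dd y,\dd x)$ \cite{CSZ23}. We will use the following form of the convergence, due to Tsai \cite{Tsai}, and his normalization of the SHF.

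\begin{theorem}[Critical window for the linear equation \cite{Tsai}]\label{th:Tsai}
There is a constant $c_j$, depending only on $j$, with the following property. Fix $\theta\in\R$ and $\varphi\in C^\infty_c(\R^2)$, and let
\begin{equation}\label{eq:window}
\beta^2=\frac{4\pi}{\log N}\Big(1+\frac{\theta+c_j}{\log N}\Big)\,.
\end{equation}
Let $\bar Y$ solve \eqref{eq:SHE} on $\R^2$ with $\bar Y_0(x)=e^{\varphi(x/\sqrt N)}$. As $N\to\infty$, the random measures $\bar Y_{Nt}(\sqrt N x)\,\dd x$, $t>0$, converge in finite-dimensional distributions, for the vague topology, to
\begin{equation}\label{eq:limit}
\int_{y\in\R^2}e^{\varphi(y)}\,\mathscr Z^\theta_{0,t}(\dd y,\dd x)\,.
\end{equation}
\end{theorem}

(In \cite{Tsai} the fundamental solution is tested against compactly supported functions. Its mean is the heat kernel, so the cutoff in $y$ can be removed.)

The KPZ equation owes its importance to the prediction that \emph{only the Hessian of $H$ at the origin matters} on large scales. In this paper we address this prediction in the critical window. To see what is involved, suppose that $\|D^2H-I\|\le\delta$, and ask \emph{for which $\delta=\delta_N$ the limit \eqref{eq:limit} survives}.

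If $\delta$ is slightly smaller than $1/N$, the answer is easy. The remainder $R(p):=H(p)-\frac12|p|^2$ has a negligible total effect over a time $N$, and the maximum principle suffices.

If $\delta$ is of order $1/\log N$, the limit changes. Indeed, for $H(p)=\frac{1+\delta}2|p|^2$ the function $(1+\delta)h$ solves the KPZ equation with noise strength $(1+\delta)\beta$, up to a constant velocity. The choice $\delta=c/\log N$ thus moves $\theta$ to $\theta+2c$.

The interesting range lies in between. There $e^h$ solves \eqref{eq:SHE} with the additional potential $R(\nabla h)$, which depends on the solution and shifts the height by a huge amount, typically of order $\delta\beta^2N$. One has to show that this shift is deterministic and linear in time \emph{up to an error $o(1)$}, although the moments of $e^h$ satisfy no closed equation. We do this for $\delta$ as large as a negative power of $\log N$.

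\subsection{Main results}
Let $N$ be a large integer. We study \eqref{eq:main} on the torus $\T=(\R/L\Z)^2$, where $\sqrt N\le L\le N$. We fix $A\in(0,\infty)$ and assume that the initial condition $h_0$ is smooth and deterministic, with
\begin{equation}\label{eq:ass}
\|h_0\|_\infty+\|\nabla h_0\|_\infty\le A\,,\qquad
0<\beta^2\le\frac{4\pi}{\log N}\Big(1+\frac{A}{\log N}\Big)\,.
\end{equation}
This covers the subcritical regime, the critical window, and everything in between. The function $H$ may depend on $N$. It is smooth and \emph{even}, with $H(0)=0$, and
\begin{equation}\label{eq:assH}
\sup_{|p|\le\log N}\|D^2H(p)-I\|\le\delta\,.
\end{equation}
Nothing is assumed on the growth of $H$ at infinity, so a solution might a priori blow up. We denote by $Y$ the solution of \eqref{eq:SHE} on $\T$ with the same noise and with $Y_0=e^{h_0}$.

\begin{theorem}[Universality]\label{th:main}
There are constants $C,N_0$, depending only on $A$ and $j$, such that the following holds for $N\ge N_0$. Assume \eqref{eq:ass} and \eqref{eq:assH} with $N^{-1}\le\delta\le(\log N)^{-5}$. Then there are a number $v$ and an event $\cG$, both independent of the choice of $h_0$, with $|v|\le C\delta\beta^2$ and $\P(\cG)\ge1-N^{-10}$. On $\cG$ the solution of \eqref{eq:main} exists up to time $N$, and for all $t\le N$ and $x\in\T$
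\begin{align}
\E\Big[\big(e^{h_t(x)-vt}-Y_t(x)\big)^2;\,\cG\Big]^{1/2}&\le C\,\delta\,(\log N)^{7/2}\,,\label{eq:L2}\\
\E\Big[\big|h_t(x)-vt-\log Y_t(x)\big|;\,\cG\Big]&\le\delta\,(\log N)^{10}\,.\label{eq:L1}
\end{align}
\end{theorem}

Both estimates are pointwise in space and time, so limit theorems for $Y$ and $\log Y$ pass directly to $h$. In Section~\ref{sec:appl} we deduce that growth equations with a \emph{fixed} nonlinearity converge to the SHF.

To our knowledge, these are the first scaling limits for two-dimensional growth equations in the isotropic KPZ class that do not have a Cole--Hopf transform. This is so even in the subcritical regime. For the KPZ equation itself, that regime was treated in \cite{CD,Gu,CSZ20}. In the critical window, the logarithms of polymer partition functions were recently shown to converge to the Critical 2D KPZ Process \cite{KPZproc}, and further approximations of the SHF are given in \cite{DHP,Sur}. As far as we know, all of these works start from a linear evolution. The heat equations of \cite{DG} are nonlinear in the noise coefficient, but their mean still solves the heat equation. The scope of universality of the SHF is noted as unclear in \cite{GN}.

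In one dimension, universality with respect to $H$ was proved by Hairer and Quastel \cite{HQ}; see also \cite{GP}. Their method needs scaling subcriticality, which fails in two dimensions. The two-dimensional results of \cite{CET,CKM}, on the anisotropic KPZ equation and on equations of Burgers type, concern models with a Gaussian invariant measure, and their limits are Gaussian.

\medskip
We now outline the proof. A truncation reduces it to the case when the bound in \eqref{eq:assH} holds for all $p\in\R^2$, which we assume in the next two statements. Given a solution $h$, let $Q_{s,t}f$ be the solution at time $t$ of the \emph{linearized equation}
\begin{equation}\label{eq:lin}
\partial_t\phi=\tfrac12\Delta\phi+\nabla H(\nabla h_t)\cdot\nabla\phi\,,\qquad\phi_s=f\,.
\end{equation}
Each $Q_{s,t}$ is a Markov operator. The starting point is that the Cole--Hopf formula remains approximately true for the \emph{difference} of two solutions, with an error that \emph{does not grow with time}. We write $\osc\psi:=\sup\psi-\inf\psi$.

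\begin{proposition}[Cole--Hopf formula for differences]\label{prop:CH}
Assume that $\sup_p\|D^2H(p)-I\|\le\delta\le\frac12$. Let $h,h'$ solve \eqref{eq:main} with the same noise, and let $\psi:=h'_0-h_0$. For all $t\ge0$ and $x\in\T$,
\begin{equation}\label{eq:CH}
\big|h'_t(x)-h_t(x)-\log\big(Q_{0,t}e^{\psi}\big)(x)\big|\le2\delta\osc\psi\,.
\end{equation}
\end{proposition}

Let $h^\flat$ be the solution started from $0$, and $Q^\flat$ its linearization. By translation invariance we can define a number $m_t$ and a probability measure $a_t$ on $\T$ by
\begin{equation}\label{eq:ma}
m_t:=\E\big[e^{h^\flat_t(x)}\big]\,,\qquad
m_t\,(a_t*f)(x):=\E\big[e^{h^\flat_t(x)}\,Q^\flat_{0,t}f(x)\big]\,.
\end{equation}
The measure $a_t$ is symmetric, since $H$ and $j$ are even. For the KPZ equation, $m_t=1$ and $a_t$ is the heat kernel $p_t$ of $\frac12\Delta$ on $\T$. In general, \eqref{eq:CH} shows that $m_ta_t$ is an approximate convolution semigroup. Since a time $t$ is reached by $O(\log N)$ doublings, the errors add up only $O(\log N)$ times.

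\begin{proposition}[Annealed local limit theorem]\label{prop:LLT}
Assume \eqref{eq:ass} and $\sup_p\|D^2H(p)-I\|\le\delta$, with $N^{-1}\le\delta\le(\log N)^{-9/2}$ and $N$ large. For $s+r\le N$ and $t\le N$,
\begin{gather}
m_{s+r}=\big(1+O(\delta\log N)\big)\,m_s\,m_r\,,\label{eq:mult}\\
\big\|\,|a_t-p_t|*j\,\big\|_2\le\frac{C\delta(\log N)^2}{\sqrt{1+t}}\,,\qquad
\|a_t-p_t\|_{\TV}\le C\delta(\log N)^{5/2}\,.\label{eq:LLT}
\end{gather}
\end{proposition}

These estimates imply that the martingale representation of $e^{h_t}/m_t$ is the mild form of \eqref{eq:SHE}, up to a small relative error. The exact renewal equation for the second moment, on which \cite{CSZ19} is based, is then replaced by an inequality. In the critical window this inequality amplifies errors only by a factor $\log N$. The argument requires $\osc h_t=O(\log N)$, which is in turn deduced from the moment bounds, by induction on time.

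Several tools are borrowed. The exponential change of variable behind \eqref{eq:CH} is classical for equations with quadratic growth; see e.g.\ \cite{Kob}. The Clark--Ocone formula was applied to the 2d KPZ equation in \cite{Gu}. Our weighted norm is a Laplace transform version of the second moment computations in \cite{BC,CSZ19}. The use of Ehrhard's inequality for lower tails of convex functions comes from \cite{PV}, and the gradient bound uses Bernstein's method.

\begin{remark}
We have not optimized the exponent $5$ in Theorem~\ref{th:main}. The example $H(p)=\frac{1+\delta}2|p|^2$ shows that it cannot be replaced by $1$. We do not treat an anisotropy of order one, which is also predicted to be irrelevant when $D^2H(0)$ is positive definite \cite{Wolf}. Nor do we treat a fixed $H$ together with a noise of fixed correlation length.
\end{remark}

\subsection{Organization of the paper}
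Section~\ref{sec:appl} contains the applications. In Section~\ref{sec:prelim} we prove Proposition~\ref{prop:CH} and collect some tools. Sections~\ref{sec:LLT} and~\ref{sec:moments} give first and second moment estimates under an a priori hypothesis. In Section~\ref{sec:proof} we verify this hypothesis and prove Theorem~\ref{th:main}. Two pathwise estimates are deferred to Appendix~\ref{sec:app}.

\section{Applications to growth models}\label{sec:appl}

Fix a smooth even function $F:\R^2\to\R$ with
\begin{equation}\label{eq:F}
D^2F(0)=\lambda I\,,\qquad\lambda\ne0\,.
\end{equation}
Any smooth $F$ with the symmetries of the square and $\Delta F(0)\neq0$ qualifies. The basic example is $F(p)=\sqrt{1+|p|^2}$, which describes growth in the normal direction, and whose Taylor expansion led to the KPZ equation in \cite{KPZ}. We assume neither convexity nor a growth condition.

Let $W^{(\ell)}$ be defined as $W$, with $j$ replaced by $\ell^{-2}j(\cdot/\ell)$, so that $\ell$ is the correlation length of the noise. On the torus of side $\ell N$ we consider
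\begin{equation}\label{eq:model}
\dd\mathsf h_t=\Big(\tfrac12\Delta\mathsf h_t+F(\nabla\mathsf h_t)\Big)\dd t+\frac{\beta}{\lambda}\,\dd W^{(\ell)}_t\,,
\qquad \lambda\,\mathsf h_0(\ell\sqrt N x)=\varphi(x)\,,
\end{equation}
where $\varphi\in C_c^\infty(\R^2)$ is fixed. Given a constant $c_N$, we define the rescaled height
\[
\mathfrak h_N(t,x):=\lambda\,\mathsf h_{\ell^2Nt}(\ell\sqrt N x)-c_N\,t\,,\qquad t\in[0,1]\,.
\]

\begin{theorem}[Convergence of growth models to the SHF]\label{th:appl}
Assume that $\ell=\ell_N\ge(\log N)^4$ and that $\beta$ satisfies the bound in \eqref{eq:ass}. Then the solution of \eqref{eq:model} exists up to time $\ell^2N$ on an event $\cG$ of probability $1-o(1)$. Moreover, the following holds for suitable constants $c_N$.
\begin{enumerate}
\item If $\beta$ is given by \eqref{eq:window}, then the random measures $e^{\mathfrak h_N(t,x)}\dd x$, $t\in(0,1]$, converge in finite-dimensional distributions, for the vague topology, to the limit \eqref{eq:limit}.
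\item If $\ell\ge(\log N)^7$, then $\mathfrak h_N$ can be coupled with the solution $\bar Y$ of \eqref{eq:SHE} on $\R^2$ started from $e^{\varphi(\cdot/\sqrt N)}$, in such a way that for $t\le1$ and $|x|\le\sqrt N/8$
\[
\E\Big[\big|\mathfrak h_N(t,x)-\log\bar Y_{Nt}(\sqrt Nx)\big|;\,\cG\Big]\le\frac{C}{(\log N)^2}\,.
\]
\end{enumerate}
\end{theorem}

In the critical window, the condition on $\ell$ is $\ell\gtrsim\beta^{-8}$. A direct comparison with the KPZ equation would require $\ell$ to be exponentially large in $\beta^{-2}$.

\begin{proof}
The field $W^{(\ell)}_{\ell^2t}(\ell x)$ has the law of $W_t(x)$. Hence
\[
h_t(x):=\lambda\,\mathsf h_{\ell^2t}(\ell x)-\big(\lambda\ell^2F(0)+\tfrac12\beta^2\|j\|_2^2\big)t
\]
solves \eqref{eq:main} with $L=N$ and $H(p)=\lambda\ell^2\{F(p/(\lambda\ell))-F(0)\}$. Since $F$ is even and satisfies \eqref{eq:F}, we have $\|D^2H(p)-I\|\le C(\log N)^2/\ell^2$ for $|p|\le\log N$. Theorem~\ref{th:main} therefore applies with $\delta=(\log N)^{-5}$, and with $\delta=C(\log N)^{-12}$ in case (2). We choose $c_N$ so that $\mathfrak h_N(t,x)=h_{Nt}(\sqrt Nx)-vNt$.

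It remains to compare the torus with the plane. Let the two white noises agree on $[-N/2,N/2)^2$, and take $t\le N$ and $|x|\le N/8$. In the Feynman--Kac formulas for $Y_t(x)$ and $\bar Y_t(x)$, the paths that stay within distance $N/8$ of $x$ give the same contribution $Y'$. The other paths have Wiener measure at most $Ce^{-cN}$. By the Cauchy--Schwarz and Jensen inequalities,
\[
\E[(Y_t(x)-Y')^2]+\E[(\bar Y_t(x)-Y')^2]\le Ce^{C\beta^2N-cN}\,,\qquad \E[(Y')^{-2}]\le Ce^{C\beta^2N}\,.
\]
As $\beta\to0$, both $\E|Y_t(x)-\bar Y_t(x)|$ and $\E|\log Y_t(x)-\log\bar Y_t(x)|$ are exponentially small in $N$. Now (1) follows from \eqref{eq:L2} and Theorem~\ref{th:Tsai}, and (2) follows from \eqref{eq:L1}.
\end{proof}

\begin{remark}
If $\beta^2=4\pi\hat\beta^2/\log N$ with $\hat\beta\in(0,1)$, the error in (2) is $o(\beta)$. Thus, for $\varphi=0$, the Edwards--Wilkinson limit of $\beta^{-1}(\log\bar Y-\E\log\bar Y)$ proved in \cite{CSZ20} also holds for $\beta^{-1}(\mathfrak h_N-\E\log\bar Y)$.
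\end{remark}

\begin{remark}
Theorem~\ref{th:main} also covers the weakly anisotropic KPZ equation, with $H(p)=\frac12\{(1+\delta)p_1^2+(1-\delta)p_2^2\}$ and $\delta\le(\log N)^{-5}$. Cole--Hopf does not linearize this equation for any $\delta>0$.
\end{remark}

\section{Preliminary results}\label{sec:prelim}

From now on, except in Subsection~\ref{sec:trunc}, we assume \eqref{eq:ass} and
\begin{equation}\label{eq:global}
\sup_{p\in\R^2}\|D^2H(p)-I\|\le\delta\,,\qquad N^{-1}\le\delta\le(\log N)^{-9/2}\,.
\end{equation}
In particular, $H$ is convex, $\frac{1-\delta}2|p|^2\le H(p)\le\frac{1+\delta}2|p|^2$ and $|\nabla H(p)|\le2|p|$. We set
\[
n:=\log N\,,\qquad\eps:=\delta n\,,\qquad B:=30\,n\,.
\]
The constants $C,c$, and those in $O(\cdot)$, depend only on $A$ and $j$, and $N$ is large in terms of $A$ and $j$. We write $P_tf:=p_t*f$ and $j_z:=j(\cdot-z)$, and $(\cF_t)$ is the filtration of the noise.

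Equation \eqref{eq:main} is solved pathwise. For $U\in C([0,\infty);C^\infty(\T))$, the function $h-U$ solves a classical semilinear parabolic equation. The solution is global, because $|\nabla H(p)|\le2|p|$ and the maximum principle prevent the gradient from blowing up. It is smooth in space and continuous in $U$, it commutes with adding constants to $h_0$, and the comparison principle holds. Since $U$ has stationary independent increments, $h$ is a strong Markov process. The linearized operators satisfy $Q_{r,t}=Q_{s,t}Q_{r,s}$ for $r\le s\le t$. We write $h^\psi$ and $Q^\psi$ when the initial condition is $\psi$.

\subsection{Proof of Proposition~\ref{prop:CH}}
Let $g:=h'-h$ and $\cL:=\partial_t-\frac12\Delta-\nabla H(\nabla h)\cdot\nabla$. The noise cancels in $g$, and Taylor's formula gives
\[
\tfrac{1-\delta}2|\nabla g|^2\le\cL g\le\tfrac{1+\delta}2|\nabla g|^2\,.
\]
Since $\cL e^{\lambda g}=\lambda e^{\lambda g}(\cL g-\frac\lambda2|\nabla g|^2)$, the function $e^{\lambda g}$ is a subsolution of \eqref{eq:lin} for $\lambda=1+\delta$ and a supersolution for $\lambda=1-\delta$. Therefore
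\[
\tfrac1{1-\delta}\log Q_{0,t}e^{(1-\delta)\psi}\le g_t\le\tfrac1{1+\delta}\log Q_{0,t}e^{(1+\delta)\psi}\,.
\]
To conclude, note that for any probability measure $Q$ and $\lambda=1\pm\delta$,
\begin{equation}\label{eq:elem}
\big|\tfrac1\lambda\log Q(e^{\lambda\psi})-\log Q(e^\psi)\big|\le2\delta\osc\psi\,.
\end{equation}
Indeed, we may assume that $|\psi|\le\osc\psi$. Each of the two terms is then within $\delta\osc\psi$ of $\log Q(e^{\lambda\psi})$.\qed

\subsection{Annealed kernels}
For deterministic smooth $\psi$ and $f$ we define
\[
\mu_t^\psi f(x):=\E\big[e^{h^\psi_t(x)}\,Q^\psi_{0,t}f(x)\big]\,.
\]
Thus $\mu_t^0f=m_t\,a_t*f$, and $\mu^{\psi+c}_t=e^c\mu_t^\psi$ for constant $c$. Given two probability measures on $\T$, we write $\nu\simeq\nu'$ if
\[
\nu(f)=(1+O(\eps))\,\nu'(f)+O(N^{-20})\qquad\text{uniformly over smooth $f$ with $0\le f\le1$.}
\]

\begin{lemma}\label{lem:ann}
The following statements hold.
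\begin{enumerate}
\item If $\|\psi\|_\infty\le2B$ and $0\le f\le1$, then for all $t\ge0$
\begin{equation}\label{eq:ann}
\mu_t^\psi f/m_t=(1+O(\eps))\,a_t*(e^\psi f)+O(N^{-20})\,.
\end{equation}
\item The function $t\mapsto m_t$ is continuous, and $|\log m_t|\le C\delta\beta^2t$.
\item We have $a_t\simeq p_t$ for $t\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f':=f+e^{-3B}$, so that $\osc\log f'\le3B+1$. We apply \eqref{eq:CH} twice, comparing the solution started from $\psi+\log f'$ first with $h^\psi$ and then with $h^\flat$. This gives, pathwise,
\begin{equation}\label{eq:twice}
e^{h_t^\psi}\,Q^\psi_{0,t}f'=e^{O(\eps)}\exp\big(h_t^{\psi+\log f'}\big)=e^{O(\eps)}\,e^{h^\flat_t}\,Q^\flat_{0,t}(e^\psi f')\,.
\end{equation}
We take expectations. Both $\mu_t^\psi1$ and $\mu^0_te^\psi$ are at most $e^{2B}m_t$, so the constant $e^{-3B}$ contributes $O(e^{-B})m_t=O(N^{-30})m_t$. This proves (1).

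Let $h^{(\lambda)}$ solve \eqref{eq:main} with nonlinearity $\frac\lambda2|p|^2$ and initial condition $\psi$. By comparison, $h^{(1-\delta)}\le h^\psi\le h^{(1+\delta)}$. By It\^o's formula, $e^{\lambda h^{(\lambda)}}$ solves a linear stochastic heat equation. Its moments are bounded on bounded time intervals, whence the continuity of $m_t$, and its mean is
\[
\E\big[e^{\lambda h^{(\lambda)}_t}\big]=e^{\frac12\lambda(\lambda-1)\beta^2\|j\|_2^2t}\,P_te^{\lambda\psi}\,.
\]
By Jensen's inequality, $\E[e^{h_t^\psi}]$ lies between the values of $\E[e^{\lambda h_t^{(\lambda)}}]^{1/\lambda}$ at $\lambda=1-\delta$ and at $\lambda=1+\delta$. Using \eqref{eq:elem} we get
\begin{equation}\label{eq:short}
\E\big[e^{h_t^\psi}\big]=e^{O(\delta\beta^2t+\delta\osc\psi)}\,P_te^\psi\,.
\end{equation}
The case $\psi=0$ gives (2). For (3), the expectation of \eqref{eq:twice} with $\psi=0$ shows that $m_t\,a_t*f'=e^{O(\eps)}\E[\exp(h_t^{\log f'})]$. For $t\le2$ this equals $e^{O(\eps)}P_tf'$ by \eqref{eq:short}, and $m_t=e^{O(\eps)}$.
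\end{proof}

\subsection{Dependence on the noise}
We need a martingale representation and a lower tail bound. Both come from the convexity of $H$.

\begin{lemma}\label{lem:CO}
The random variable $h_t(x)$ is a convex function of the path $U$, and
\begin{equation}\label{eq:CO}
e^{h_t(x)}=\E\big[e^{h_t(x)}\big]+\beta\int_0^t\!\int_\T\big(\mu^{h_s}_{t-s}\,j_z\big)(x)\;\xi(\dd s,\dd z)\,.
\end{equation}
\end{lemma}

\begin{proof}
A convex combination of two solutions is a supersolution of the equation driven by the same combination of the two paths $U$. This gives convexity.

Next let $\phi\in L^2([0,t]\times\T)$ and $\eta\in\R$, and let $h^{[\eta]}$ be the solution with $\xi$ replaced by $\xi+\eta\phi$. With $\cL$ as in the proof of Proposition~\ref{prop:CH}, convexity of $H$ gives $\cL(h^{[\eta]}-h)\ge\eta\beta\,j*\phi$. Hence
\[
h^{[\eta]}_t(x)-h_t(x)\ge\eta\beta\int_0^tQ_{s,t}(j*\phi_s)(x)\,\dd s\ge-|\eta|\,\beta\sqrt t\,\|j\|_2\|\phi\|_2\,.
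\]
Exchanging the roles of the two solutions, we see that $h_t(x)$ is Lipschitz along Cameron--Martin directions. It therefore has Gaussian tails and a bounded Malliavin derivative; see \cite[Chapters~4--5]{Bog}. The first inequality holds for both signs of $\eta$, so it identifies this derivative as $D_{s,z}h_t(x)=\beta\,Q_{s,t}j_z(x)$. By the Markov property,
\[
\E\big[D_{s,z}e^{h_t(x)}\,\big|\,\cF_s\big]=\beta\,\big(\mu^{h_s}_{t-s}\,j_z\big)(x)\,,
\]
and \eqref{eq:CO} is the Clark--Ocone formula.
\end{proof}

\begin{lemma}\label{lem:neg}
Let $Z>0$ be such that $\log Z$ is a continuous convex function of $U$. Suppose that $\P(Z\ge c)\ge c/n$ and $\P(Z>n^{5/2})\le C/n^4$. Then $\E[Z^{-2}]\le n^{12}$ for $N$ large.
\end{lemma}

\begin{proof}
Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality \cite{Ehr} (see \cite[\S4.2]{Bog} for infinite dimension) states that $\Phi^{-1}$ of the Gaussian measure is concave under Minkowski combinations of convex sets. Hence $G(s):=\Phi^{-1}(\P(\log Z\le s))$ is concave. With $w:=\log n$ and $s_0:=\log c-1$, the assumptions give
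\[
G(s_0)\le(1+o(1))\sqrt{2w}\,,\qquad G(\tfrac52w)\ge(2+o(1))\sqrt{2w}\,.
\]
By concavity, $G(s_0-yw)\le(1.01-0.39\,y)\sqrt{2w}$ for all $y\ge0$. It follows that
\[
\E[Z^{-2}]\le e^{-2s_0}\Big(1+2w\int_0^\infty n^{\,2y-(0.39y-1.01)_+^2}\,\dd y\Big)\,.
\]
The exponent has maximum less than $11.8$, and it decays quadratically for large $y$.
\end{proof}

\section{Proof of Proposition~\ref{prop:LLT}}\label{sec:LLT}

Let $X^\flat_t:=e^{h^\flat_t}/m_t$, and define the stopping time
\[
\tau:=\inf\big\{t\ge0:\ \|\log X^\flat_t\|_\infty\ge B\big\}\,.
\]
For an integer $1\le T\le N$ we consider the hypothesis
\begin{equation}\label{eq:HT}
\P(\tau\le T)\le N^{-50}\,.\tag{$\mathbf H_T$}
\end{equation}
In this section we assume \eqref{eq:HT}. We prove \eqref{eq:mult} for $s\le T$ and $s+r\le N$, and \eqref{eq:LLT} for $t\le T$, \emph{with constants that do not depend on $T$}. The proof of Proposition~\ref{prop:LLT} is completed in Subsection~\ref{sec:boot}, where we show that $(\mathbf H_N)$ holds.

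\subsection{Proof of \eqref{eq:mult}}
We prove at the same time that
\begin{equation}\label{eq:semi}
a_{s+r}\simeq a_s*a_r\qquad\text{for $s\le T$ and $s+r\le N$.}
\end{equation}
For $u\le T$ let
\[
\Gamma(u):=\sup\{m_sm_r/m_{s+r}:\ 0\le s\le u,\ 0\le r\le N-s\}\,.
\]
This is a continuous function with $\Gamma(0)=1$. Fix $u$ with $\Gamma(u)\le2$, and let $s\le u$.

By continuity of paths, $h^\flat_\tau\le\log m_\tau+B$. The strong Markov property and the comparison principle give, for $s\le t\le N$,
\begin{equation}\label{eq:bad}
\E\big[e^{h^\flat_t(x)};\,\tau\le s\big]\le e^B\,\E\big[m_\tau m_{t-\tau};\,\tau\le s\big]\le2N^{-20}m_t\,.
\end{equation}

Now let $0\le f\le1$. We write $Q^\flat_{0,s+r}=Q^\flat_{s,s+r}Q^\flat_{0,s}$ and condition on $\cF_s$. On $\{\tau>s\}$ we may apply \eqref{eq:ann} with $\psi=\log X^\flat_s$ and with $Q^\flat_{0,s}f$ in place of $f$. This yields
\begin{multline*}
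\E\big[e^{h^\flat_{s+r}(x)}Q^\flat_{0,s+r}f(x);\,\tau>s\big]\\
=m_sm_r\Big\{(1+O(\eps))\,\E\big[a_r*(X^\flat_s\,Q^\flat_{0,s}f)(x);\,\tau>s\big]+O(N^{-20})\Big\}\,.
\end{multline*}
We remove the restriction $\tau>s$ on both sides by \eqref{eq:bad}, used with $t=s+r$ and with $t=s$. Since $\E[X^\flat_s\,Q^\flat_{0,s}f]=a_s*f$, we obtain
\[
m_{s+r}\big\{a_{s+r}*f+O(N^{-20})\big\}=m_sm_r\big\{(1+O(\eps))\,a_r*a_s*f+O(N^{-20})\big\}\,.
\]
The choice $f=1$ gives \eqref{eq:mult}, because $N^{-20}\le\eps$, and then \eqref{eq:semi} follows. In particular, $\Gamma(u)\le2$ implies $\Gamma(u)\le\frac32$. By continuity $\Gamma(T)\le\frac32$, so we may take $u=T$.\qed

\subsection{Proof of \eqref{eq:LLT}}
The relation $\nu\simeq\nu'$ extends to Borel functions $0\le f\le1$ by approximation. It then says that the positive parts of $\nu-(1+C\eps)\nu'$ and of $(1-C\eps)\nu'-\nu$ have mass $O(N^{-20})$. Truncating the Radon--Nikodym derivative, we find a Borel function $g$ with
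\begin{equation}\label{eq:dec}
\|\nu-g\,\nu'\|_{\TV}\le CN^{-20}\,,\qquad\|g-1\|_\infty\le C\eps\,,
\end{equation}
and $g$ can be taken even if $\nu,\nu'$ are symmetric. (Here $\|\cdot\|_{\TV}$ is the total mass of the absolute value.) For $t\le2$, the bounds \eqref{eq:LLT} now follow from Lemma~\ref{lem:ann}(3).

For $2<t\le T$, write $t=2^kt_0$ with $t_0\in(1,2]$, and set $t_i:=2^it_0$. Note that $2^k\le N$, so $k\le2n$. We proceed in three steps.

\medskip\noindent\textbf{Step 1.} We remove the additive errors. Let $g_0$ be given by \eqref{eq:dec} for the relation $a_{t_0}\simeq p_{t_0}$, and $g_{i+1}$ for the relation $a_{t_{i+1}}\simeq a_{t_i}*a_{t_i}$. Define even probability densities
\[
b_0:=c_0\,g_0\,p_{t_0}\,,\qquad b_{i+1}:=c_{i+1}\,g_{i+1}\,(b_i*b_i)\,,
\]
where the $c_i=1+O(\eps)$ are normalizing constants. Then, pointwise,
\begin{equation}\label{eq:b}
b_0=(1+O(\eps))\,p_{t_0}\,,\qquad b_{i+1}=(1+O(\eps))\,b_i*b_i\,.
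\end{equation}
Let $d_i:=\|a_{t_i}-b_i\|_{\TV}$. The distance between $a_{t_{i+1}}$ and $g_{i+1}(b_i*b_i)$ is at most $2(1+C\eps)d_i+CN^{-20}$, and normalizing at most doubles it. Thus $d_{i+1}\le5d_i+CN^{-20}$, and $d_0\le CN^{-20}$. Hence
\begin{equation}\label{eq:dk}
\|a_t-b_k\|_{\TV}\le C\,5^kN^{-20}\le CN^{-17}\,.
\end{equation}

\medskip\noindent\textbf{Step 2.} We compare Fourier coefficients. Fix a nonzero frequency $q\in\frac{2\pi}L\Z^2$ and let
\[
x_i:=1-\hat b_i(q)=\int_\T(1-\cos q\cdot x)\,b_i(x)\,\dd x\,,\qquad y_i:=1-\hat p_{t_i}(q)\in(0,1)\,.
\]
The integrand is nonnegative, so \eqref{eq:b} gives
\[
x_0=(1+O(\eps))\,y_0\,,\qquad x_{i+1}=(1+O(\eps))\,x_i(2-x_i)\,,
\]
while $y_{i+1}=y_i(2-y_i)$. The ratio $\rho_i:=x_i/y_i$ therefore satisfies
\[
\rho_{i+1}=(1+O(\eps))\Big\{1+(\rho_i-1)\,\frac{2-y_i-\rho_iy_i}{2-y_i}\Big\}\,.
\]
The last fraction lies in $[-1,1]$ whenever $\rho_i\in[0,2]$. In that case $|\rho_{i+1}-1|\le|\rho_i-1|+C\eps$. Since $k\le2n$ and $\eps n$ is small, induction gives
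\begin{equation}\label{eq:Fourier}
\sup_q|\hat b_i(q)-\hat p_{t_i}(q)|\le C\eps n\qquad\text{for all $i\le k$.}
\end{equation}

\medskip\noindent\textbf{Step 3.} We pass to $L^2$ and total variation. We have $b_i*b_i-p_{t_{i+1}}=(b_i-p_{t_i})*(b_i+p_{t_i})$. By \eqref{eq:b}, \eqref{eq:Fourier} and Parseval's identity,
\[
\|b_{i+1}-p_{t_{i+1}}\|_2\le C\eps\|b_i\|_2+C\eps n\,\|b_i+p_{t_i}\|_2\,.
\]
Recall that $\|p_s\|_2^2=p_{2s}(0)\asymp1/s$ for $s\le L^2$. Hence $D_i:=\|b_i-p_{t_i}\|_2/\|p_{t_i}\|_2$ satisfies $D_0\le C\eps$ and $D_{i+1}\le C\eps n(2+D_i)$. It follows that
\begin{equation}\label{eq:bL2}
\|b_k-p_t\|_2\le C\eps n/\sqrt t\,.
\end{equation}
The first bound in \eqref{eq:LLT} follows from \eqref{eq:dk}, \eqref{eq:bL2} and Young's inequality.

For the second one, write $\|b_k-p_t\|_1=2\int(p_t-b_k)_+$. The ball of radius $2\sqrt{tn}$ contributes at most $C\eps n^{3/2}$, by \eqref{eq:bL2} and the Cauchy--Schwarz inequality. Its complement has $p_t$-measure at most $N^{-2}$. Together with \eqref{eq:dk}, this completes the proof.\qed

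\section{Second moment estimates}\label{sec:moments}

Let $h_0$ satisfy \eqref{eq:ass}, and set $X_t:=e^{h_t}/m_t$. By comparison, $|h_t-h^\flat_t|\le A$, so that
\begin{equation}\label{eq:Xbound}
\|\log X_t\|_\infty\le2B\qquad\text{on }\{t<\tau\}\,.
\end{equation}

\begin{proposition}\label{prop:moments}
Assume \eqref{eq:HT}. For all $t\le T$ and $x\in\T$, with $C$ independent of $T$,
\begin{gather}
\E\big[(X_t(x)-Y_t(x))^2;\,t<\tau\big]\le C\delta^2n^7\,,\qquad\E\big[X_t(x)^2;\,t<\tau\big]\le Cn\,,\label{eq:m2}\\
\E\big[X_t(x)^{-2}\big]\le n^{12}\,,\qquad\E\big[Y_t(x)^{-2}\big]\le n^{12}\,.\label{eq:mneg}
\end{gather}
\end{proposition}

\begin{proof}
We divide the proof into four steps.

\medskip\noindent\textbf{Step 1.} We bound the linear part. For a predictable random field $Z$ define
\begin{gather*}
(\cN Z)_t(x):=\beta\int_0^t\!\int_\T P_{t-s}(Z_s\,j_z)(x)\,\xi(\dd s,\dd z)\,,\\
\|Z\|_*:=\sup_{t\le T,\,x\in\T}e^{-\sigma t/N}\,\E[Z_t(x)^2]^{1/2}\,,
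\end{gather*}
where $\sigma\ge1$ is a constant to be fixed. The mild form of \eqref{eq:SHE} is $Y_t=P_te^{h_0}+(\cN Y)_t$. For any finite positive measure $\nu$, Minkowski's inequality gives
\begin{equation}\label{eq:Mink}
\int_\T\E\Big[\big(\nu*(Z_s\,j_z)(x)\big)^2\Big]\dd z\le e^{2\sigma s/N}\,\|Z\|_*^2\,\|\nu*j\|_2^2\,.
\end{equation}
Next, $\|p_r*j\|_2^2$ is bounded by $\|j\|_2^2$, and also by
\[
p_{2r}(0)\le\Big(\frac1{\sqrt{4\pi r}}+\frac1L\Big)^2\le\frac1{4\pi r}+\frac C{\sqrt{rN}}\qquad(r\le N)\,.
\]
By It\^o's isometry, the squared operator norm of $\cN$ is thus at most
\[
\beta^2\int_0^Ne^{-2\sigma r/N}\|p_r*j\|_2^2\,\dd r\le\Big(1+\frac An\Big)\Big(1-\frac{\log\sigma-C}n\Big)\,.
\]
We fix $\sigma=\sigma(A,j)$ so large that this is at most $1-2/n$. Then
\begin{equation}\label{eq:contr}
\|\cN Z\|_*^2\le(1-2/n)\,\|Z\|_*^2\,,\qquad\|\cN Z\|_*\le(1-1/n)\,\|Z\|_*\,.
\end{equation}
The norm $\|Y\|_*$ is finite by the Feynman--Kac formula, and $\cN Y$ is centered. Hence $\|Y\|_*^2\le e^{2A}+(1-2/n)\|Y\|_*^2$, that is,
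\begin{equation}\label{eq:Y2}
\|Y\|_*\le C\sqrt n\,.
\end{equation}

\medskip\noindent\textbf{Step 2.} We derive an approximate mild equation for $X$. By \eqref{eq:CO},
\[
X_t(x)=\E[X_t(x)]+\beta\int_0^t\!\int_\T G_{t,x}(s,z)\,\xi(\dd s,\dd z)\,,\qquad
G_{t,x}(s,z):=\frac{m_s}{m_t}\big(\mu_{t-s}^{\log X_s}j_z\big)(x)\,.
\]
On $\{s<\tau\}$ we can use \eqref{eq:Xbound} and apply \eqref{eq:ann} to $f=j_z/\|j\|_\infty$. Together with \eqref{eq:mult}, this gives
\[
G_{t,x}(s,z)=(1+O(\eps))\,a_{t-s}*(X_s\,j_z)(x)+O(N^{-20})\,.
\]
Therefore, on $\{s<\tau\}$,
\begin{equation}\label{eq:Gerr}
\big|G_{t,x}(s,z)-P_{t-s}(X_s\,j_z)(x)\big|\le\nu_{t-s}*(X_s\,j_z)(x)+CN^{-20}\,,
\end{equation}
where $\nu_r:=C\eps\,p_r+2|a_r-p_r|$. By \eqref{eq:LLT} we have $\|\nu_r*j\|_2^2\le C\delta^2n^4/(1+r)$.

Set $\hat X_t:=X_t\ind_{\{t<\tau\}}$ and $\hat Y_t:=Y_t\ind_{\{t<\tau\}}$. Both have finite norm. Define
\[
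\cE_t(x):=\beta\int_0^t\!\int_\T\ind_{\{s<\tau\}}\big\{G_{t,x}(s,z)-P_{t-s}(X_s\,j_z)(x)\big\}\,\xi(\dd s,\dd z)\,.
\]
By It\^o's isometry, \eqref{eq:Gerr} and \eqref{eq:Mink}, and since $\beta^2n\le C$,
\begin{equation}\label{eq:E}
\|\cE\|_*^2\le C\beta^2\int_0^N\Big(\frac{\delta^2n^4}{1+r}\,\|\hat X\|_*^2+L^2N^{-40}\Big)\dd r\le C\delta^2n^4\,\|\hat X\|_*^2+N^{-36}\,.
\end{equation}
For the mean, \eqref{eq:ann} with $f=1$ and the second bound in \eqref{eq:LLT} give
\begin{equation}\label{eq:mean}
\big|\E[X_t(x)]-P_te^{h_0}(x)\big|\le C\delta n^{5/2}\,.
\end{equation}

\medskip\noindent\textbf{Step 3.} We compare $X$ and $Y$. By the local property of stochastic integrals, on the event $\{t<\tau\}$ we have
\[
X_t-Y_t=\big(\E[X_t]-P_te^{h_0}\big)+\big(\cN(\hat X-\hat Y)\big)_t+\cE_t\,.
\]
Let $D:=\|\hat X-\hat Y\|_*$. By \eqref{eq:Y2} we have $\|\hat X\|_*\le C\sqrt n+D$. Using \eqref{eq:contr}, \eqref{eq:E} and \eqref{eq:mean}, we obtain
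\[
D\le C\delta n^{5/2}+(1-1/n)\,D+C\delta n^2\,(\sqrt n+D)\,.
\]
Since $C\delta n^2\le\frac1{2n}$ by \eqref{eq:global}, we conclude that $D\le C\delta n^{7/2}$. This proves \eqref{eq:m2}.

\medskip\noindent\textbf{Step 4.} We bound the negative moments. Write $X=X_t(x)$ and $Y=Y_t(x)$. We have $\E[Y]\ge e^{-A}$ and $\E[Y^2]\le Cn$. By the Paley--Zygmund inequality, $\P(Y\ge2c)\ge2c/n$ for a small constant $c$. By \eqref{eq:m2}, \eqref{eq:global} and \eqref{eq:HT},
\[
\P(|X-Y|\ge c)\le C\delta^2n^7+N^{-50}\le C/n^2\,,
\]
so that $\P(X\ge c)\ge c/n$. Chebyshev's inequality and \eqref{eq:HT} show that each of $X$ and $Y$ exceeds $n^{5/2}$ with probability at most $C/n^4$. Their logarithms are convex functions of $U$ by Lemma~\ref{lem:CO}. Now \eqref{eq:mneg} follows from Lemma~\ref{lem:neg}.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

Let $\Omega_0$ be the event that $\|W_t-W_k\|_{C^3(\T)}\le n^{2/3}$ for all integers $0\le k\le N$ and all $t\in[k,k+2]$. For one $k$ and one unit square, the corresponding supremum has a Gaussian tail, uniformly in $N$. A union bound over $O(N^3)$ choices gives
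\begin{equation}\label{eq:Omega}
\P(\Omega_0^c)\le CN^3e^{-cn^{4/3}}\le N^{-60}\,.
\end{equation}
The next lemma is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:path}
On $\Omega_0$, any solution $h$ has the following properties, for every integer $0\le k\le N$.
\begin{enumerate}
\item For $t\in[k,k+2]$ we have $e^{\pm2h_t}\le e^{Cn^{1/3}}P_{t-k}\,e^{\pm2h_k}$.
\item If $h$ has oscillation at most $3B$ on $[k,k+2]\times\T$, then $\|\nabla h_t\|_\infty\le Cn^{7/12}$ for $t\in[k+1,k+2]$. If moreover $k=0$ and $\|\nabla h_0\|_\infty\le A$, the bound holds for all $t\in[0,2]$.
\end{enumerate}
\end{lemma}

\subsection{Proof of $(\mathbf H_N)$}\label{sec:boot}
We argue by induction on $T$. On $\Omega_0$, Lemma~\ref{lem:path}(1) and Lemma~\ref{lem:ann}(2) give $\|\log X^\flat_t\|_\infty\le Cn^{1/3}<B$ for $t\le2$. Thus $\tau>2$ on $\Omega_0$, and $(\mathbf H_1)$ holds.

Assume \eqref{eq:HT} for some $T\le N-1$. If $\Omega_0$ occurs and $\tau\le T+1$, then $\tau\in[k+1,k+2]$ for an integer $0\le k\le T-1$. We have $|\log m_\tau-\log m_k|\le C$, by \eqref{eq:mult} with $s=k$ and Lemma~\ref{lem:ann}(2). Since $p_r\le C$ for $r\in[1,2]$, Lemma~\ref{lem:path}(1) yields
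\[
e^{2B}\le\sup_x\big\{X^\flat_\tau(x)^2+X^\flat_\tau(x)^{-2}\big\}\le e^{Cn^{1/3}}\,\ind_{\{k<\tau\}}\int_\T\big\{X^\flat_k(x)^2+X^\flat_k(x)^{-2}\big\}\,\dd x\,.
\]
By Proposition~\ref{prop:moments} with $h_0=0$, the right hand side has mean at most $e^{Cn^{1/3}}L^2(Cn+n^{12})\le N^3$. We apply Markov's inequality and sum over $k$. Recalling that $e^{2B}=N^{60}$, we get
\[
\P(\tau\le T+1)\le N^{-60}+N\cdot N^3\cdot N^{-60}\le N^{-50}\,.
\]
This is $(\mathbf H_{T+1})$. No constant depends on $T$, so $(\mathbf H_N)$ holds for all large $N$. In particular, Proposition~\ref{prop:LLT} is proved.\qed

\subsection{Proof of \eqref{eq:L2} and \eqref{eq:L1} under \eqref{eq:global}}
We set
\[
\cG:=\Omega_0\cap\{\tau>N\}\,,\qquad v:=\frac1N\log m_N\,.
\]
Then $\P(\cG)\ge1-N^{-10}$, and $|v|\le C\delta\beta^2$ by Lemma~\ref{lem:ann}(2).

The function $\omega(t):=\log m_t-vt$ vanishes at $t=N$, and by \eqref{eq:mult} it is additive on $[0,N]$ up to errors $O(\eps)$. Let $M:=\sup_{[0,N]}|\omega|$. For $t\le N/2$ we have $|\omega(t)|\le\frac12|\omega(2t)|+C\eps$, and for $t>N/2$ we have $|\omega(t)|\le|\omega(N-t)|+C\eps$. Hence $M\le\frac12M+2C\eps$, which means that
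\begin{equation}\label{eq:v}
m_t=e^{vt+O(\eps)}\qquad\text{for all }t\le N\,.
\end{equation}
Thus $e^{h_t-vt}=(1+O(\eps))X_t$, and \eqref{eq:L2} follows from \eqref{eq:m2}.

Next we use $|\log X-\log Y|\le|X-Y|\,(X^{-1}+Y^{-1})$. By the Cauchy--Schwarz inequality, \eqref{eq:m2}, \eqref{eq:mneg} and \eqref{eq:v},
\begin{equation}\label{eq:L1bis}
\E\big[|h_t(x)-vt-\log Y_t(x)|;\,\cG\big]\le C\delta n^{7/2}\,n^6+C\eps\le C\delta n^{19/2}\,.
\end{equation}
This implies \eqref{eq:L1}.

Finally, on $\cG$ we have $|h_t-vt|\le B+A+1$ for all $t\le N$. So the oscillation of $h$ on each set $[k,k+2]\times\T$ with $k\le N-2$ is at most $3B$, and Lemma~\ref{lem:path}(2) gives
\begin{equation}\label{eq:grad}
\sup_{t\le N}\|\nabla h_t\|_\infty\le Cn^{7/12}\qquad\text{on }\cG\,.
\end{equation}

\subsection{Removing the global bound on the Hessian}\label{sec:trunc}
Assume now only the hypotheses of Theorem~\ref{th:main}. Let $\chi$ be a smooth radial function supported in the unit ball, with $\chi(p)=1$ for $|p|\le\frac12$. With $R(p)=H(p)-\frac12|p|^2$, define
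\[
\tilde H(p):=\tfrac12|p|^2+\chi(p/n)\,R(p)\,.
\]
We have $R(0)=0$ and $\nabla R(0)=0$. By \eqref{eq:assH}, $|R(p)|\le\delta|p|^2$ and $|\nabla R(p)|\le\delta|p|$ for $|p|\le n$. Hence $\sup_p\|D^2\tilde H(p)-I\|\le C\delta$, and $\tilde H$ satisfies \eqref{eq:global} with $C\delta$ in place of $\delta$.

Let $v$ and $\cG$ be those associated with $\tilde H$. By \eqref{eq:grad}, on $\cG$ the solution for $\tilde H$ has gradient less than $n/2$ up to time $N$. Since $\tilde H=H$ on this ball, it solves the original equation \eqref{eq:main}, and smooth solutions are unique. The bounds \eqref{eq:L2} and \eqref{eq:L1bis} for $\tilde H$ now give \eqref{eq:L2} and \eqref{eq:L1} for $H$.\qed

\appendix

\section{Pathwise estimates}\label{sec:app}

We prove Lemma~\ref{lem:path}. Fix $k$ and work on the time interval $[k,k+2]$. Let $\bar U_t:=U_t-U_k$. Since $\beta\le C/\sqrt n$, on $\Omega_0$ we have $\|\bar U_t\|_{C^3}\le K:=Cn^{1/6}$. The function $g:=h-\bar U$ solves
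\begin{equation}\label{eq:g}
\partial_tg=\tfrac12\Delta g+\tfrac12\Delta\bar U+H(\nabla g+\nabla\bar U)\,,\qquad g_k=h_k\,.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:path}(1)}
We have $0\le H(p+p')\le\frac34|p+p'|^2\le|p|^2+3|p'|^2$. By \eqref{eq:g}, for both signs,
\[
(\partial_t-\tfrac12\Delta)\,e^{\pm2g}=2e^{\pm2g}\Big\{\pm\tfrac12\Delta\bar U\pm H(\nabla g+\nabla\bar U)-|\nabla g|^2\Big\}\le CK^2\,e^{\pm2g}\,.
\]
The claim follows from the maximum principle and $|h-g|\le K$.\qed

\subsection{Proof of Lemma~\ref{lem:path}(2)}
Let $b:=\nabla H(\nabla h)$, $\cL:=\partial_t-\frac12\Delta-b\cdot\nabla$ and $z:=|\nabla g|^2$. Note that $|b|\le2|\nabla h|\le C(\sqrt z+K)$. Differentiating \eqref{eq:g} gives $\cL\,\partial_ig=\frac12\Delta\partial_i\bar U+b\cdot\nabla\partial_i\bar U$. Hence
\[
\cL z=2\sum_i\partial_ig\;\cL\,\partial_ig-|D^2g|^2\le CK(z+K^2)\,.
\]
Uniform convexity and $H(0)=0$ give $H(p)-\nabla H(p)\cdot p\le-\frac14|p|^2$, so that
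\[
\cL g=\tfrac12\Delta\bar U+H(\nabla h)-b\cdot\nabla h+b\cdot\nabla\bar U\le-\tfrac18|\nabla h|^2+CK^2\le-\tfrac1{16}z+CK^2\,.
\]
Let $\zeta(t):=t-k$ for the first claim, and $\zeta\equiv1$ for the second. If $C_1$ is a large enough constant, the function $\Theta:=\zeta z+C_1Kg$ satisfies $\cL\Theta\le CK^3$. By the maximum principle, on $[k,k+2]\times\T$,
\[
\zeta z\le\zeta(k)\,\|\nabla h_k\|_\infty^2+C_1K\,(3B+2K)+CK^3\le Cn^{7/6}\,.
\]
Since $|\nabla h|\le\sqrt z+CK$, the proof is complete.\qed

\end{document}
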